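\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\origin}{\mathbf{0}}
\newcommand{\ybul}{Y_\bullet}
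\newcommand{\EnK}{E_{nK}}
\newcommand{\Enn}{E_{nn}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Transcendental positivity and Newton--Okounkov bodies]{Local positivity of transcendental classes and Newton--Okounkov bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper shows how to recognize local positivity of a big $(1,1)$-class on a compact K\"ahler manifold from a single Newton--Okounkov body. It also determines how accurately the body has to be known near the origin for this purpose.

The theory of Kaveh--Khovanskii \cite{KK} and Lazarsfeld--Musta\c t\u a \cite{LM} attaches a convex body $\Delta_{\ybul}(D)\subseteq\RR^n_+$ to a big $\RR$-divisor $D$ and an admissible flag $\ybul$ on a smooth projective $n$-fold. Write $\Delta_t=\{a\in\RR^n_+\mid a_1+\dots+a_n\leq t\}$. For flags centered at a point $x$, K\"uronya and Lozovanu \cite{KL1} proved that
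\begin{align*}
x\notin\mathbf{B}_-(D)\ &\Leftrightarrow\ \origin\in\Delta_{\ybul}(D),\\
x\notin\mathbf{B}_+(D)\ &\Leftrightarrow\ \Delta_t\subseteq\Delta_{\ybul}(D)\text{ for some }t>0,
\end{align*}
the second equivalence under the assumption that $Y_1$ is ample. Choi--Hyun--Park--Won \cite{CHPW} removed this assumption, infinitesimal flags were treated in \cite{KL2}, and Park--Shin \cite{PS} gave a common proof.

These later results rest on a theorem of Ein--Lazarsfeld--Musta\c t\u a--Nakamaye--Popa \cite[Theorem 5.7]{ELMNP}: restricted volumes tend to zero along the components of $\mathbf{B}_+(D)$. Its K\"ahler counterpart is a conjecture of Collins and Tosatti \cite{CT2}. The literature covers nef classes \cite{CT1}, classes with a Zariski decomposition \cite{CT2}, and divisorial components \cite{Vu,WN}.

Now let $\alpha$ be a big class on a compact K\"ahler manifold $(X,\omega)$ of dimension $n\geq2$. The two base loci become the non-nef locus $\Enn(\alpha)$ and the non-K\"ahler locus $\EnK(\alpha)$. The body $\Delta_{\ybul}(\alpha)$ was defined by Deng \cite{Deng}, and its volume was computed by Darvas--Reboulet--Witt Nystr\"om--Xia--Zhang \cite{DRWXZ}.

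By a \emph{flag centered at $x$} we mean either an admissible flag on $X$, which we call \emph{ordinary}, or an \emph{infinitesimal} flag on the blow-up of $x$. Flags of the second kind always exist. We write their bodies in coordinates in which the inverted simplex of \cite{KL2} becomes $\Delta_t$. The failure of the inclusion $\Delta_t\subseteq\Delta_{\ybul}(\alpha)$ is measured by
\[
\delta_{\ybul}(\alpha;t)=\max_{a\in\Delta_t}\operatorname{dist}\big(a,\Delta_{\ybul}(\alpha)\big).
\]

The first equivalence above carries over without much difficulty.

\begin{theoremA}
Let $\ybul$ be any flag centered at $x\in X$. Then $x\notin\Enn(\alpha)$ if and only if $\origin\in\Delta_{\ybul}(\alpha)$.
\end{theoremA}

Our main result extends the second equivalence and weakens the condition on the body.

\begin{theoremB}
For a big class $\alpha$ and a point $x\in X$, the following are equivalent.
\begin{enumerate}
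\item $x\notin\EnK(\alpha)$.
\item For every flag $\ybul$ centered at $x$ there is a $t>0$ with $\Delta_t\subseteq\Delta_{\ybul}(\alpha)$.
\item For some flag $\ybul$ centered at $x$ one has $\liminf_{t\to0}\delta_{\ybul}(\alpha;t)/t^{n-1}=0$.
\end{enumerate}
If $\alpha$ is nef and $\ybul$ is an ordinary flag centered at $x$, these are also equivalent to
\begin{enumerate}
\item[(4)] The closed cone spanned by $\Delta_{\ybul}(\alpha)$ is $\RR^n_+$.
\end{enumerate}
\end{theoremB}

Condition (3) is optimal. In every dimension there is a projective example with $x\in\EnK(\alpha)$ and $\delta_{\ybul}(\alpha;t)=O(t^{n-1})$ for an infinitesimal flag (Example~\ref{ex:inf}). Condition (4) strengthens the ampleness criteria of \cite{KL1,CHPW} for divisors as well (Corollary~\ref{cor:kahler}). For $n\geq4$ it fails to imply (1) without nefness (Example~\ref{ex:ord}).

The source of Theorem B is a quantitative form of the Collins--Tosatti conjecture. Let $E_Z$ be the prime divisor over $X$ that computes multiplicities at a general point of $Z$.

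\begin{theoremC}
Let $Z$ be an irreducible component of $\EnK(\alpha)$ of codimension $c$. For every $\eta>0$, as $s\to0^+$,
\[
\vol_{X|Z}(\alpha+s\omega)=O(s^{1-\eta}),\qquad \vol(\alpha)-\vol(\alpha-sE_Z)=O(s^{c+1-\eta}).
\]
If $c=1$, one can take $\eta=0$.
\end{theoremC}

As in \cite[Section 5]{ELMNP}, where the idea is attributed to Nakamaye, we play the restricted volume against a linear lower bound for orders of vanishing along $Z$. In place of counting sections, we use multiplicities along $Z$ and a second-order volume estimate in the spirit of the orthogonality estimate of \cite{BDPP}. This step relies on the transcendental Morse inequality, recently proved by Tosatti \cite{Tos2}.

Two refinements remain undecided here. We do not know whether $\eta=0$ is allowed when $c\geq2$. We also do not know the best exponent in (3) when only ordinary flags are used; it lies between $n-2$ and $n-1$.

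Section 1 collects notation and the results we quote. Theorems A, B and C are proved in Sections 2, 3 and 4, respectively. Section 4 does not depend on Section 3.

\section{Notation and preliminaries}

\subsection{Notation}
Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\geq2$, $\omega$ is a K\"ahler form, and $\alpha\in H^{1,1}(X,\RR)$ is big. Forms and divisors are denoted by the same letters as their classes. We normalize $dd^c$ so that $dd^c\log|f|=[f=0]$.

A \emph{model} is a composition $\pi\colon Y\to X$ of blow-ups with smooth centers. Models are K\"ahler, and any two are dominated by a third. Classes and $\QQ$-divisors on models are identified with their pullbacks. The coefficient of a divisor $N$ along a prime divisor $F$ is written $v_F(N)$. For an irreducible analytic set $Z\subsetneq X$, we obtain $E_Z$ by taking an embedded resolution of $Z$ and blowing up its strict transform, and we put $\ord_Z=v_{E_Z}$.

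A closed positive current $T$ has \emph{analytic singularities}, of type $\fa^\lambda$, if its local potentials are $\lambda\log\max_j|f_j|+O(1)$, where $\lambda\in\QQ_{>0}$ and the $f_j$ generate a coherent ideal $\fa$. We write $\Sing T$ for the zero set of $\fa$. We put $N(T)=\lambda\divi(\fa)$, a divisor on a model that can be taken to be an isomorphism outside $\Sing T$. The set of K\"ahler currents with analytic singularities in a class $\xi$ is denoted by $\sK(\xi)$.

For a class $\xi$ on a model, let $\sN(\xi)$ be the set of effective $\QQ$-divisors $N$ on models such that $\xi-N$ contains a closed positive current with bounded potentials. In particular, $\xi-N$ is nef. The set $\sN(\xi)$ contains $N(T)$ for every positive current $T\in\xi$ with analytic singularities. We use the following facts freely.
\begin{itemize}
\item One has $\sN(\xi)\subseteq\sN(\xi+s\omega)$ for $s\geq0$, and $\sN(\xi-G)+G\subseteq\sN(\xi)$ for effective $\QQ$-divisors $G$. The sets $\sN(\xi)$ are compatible with rational convex combinations of classes.
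\item If $N,N'\in\sN(\xi)$, then the maximum of the two potentials defines $\min(N,N')\in\sN(\xi)$. Its coefficient along every prime divisor $F$ over $X$ is $\min(v_F(N),v_F(N'))$.
\item Let $P,P'$ be nef, with $P-P'$ the sum of a nef class and an effective divisor $G$. Expanding $P^k-P'^k$ gives
\begin{equation}\label{eq:mono}
P^n-P'^n\geq P^{n-1}\cdot G\geq 0,\qquad P^k\cdot V\geq P'^k\cdot V
\end{equation}
for every irreducible $V\not\subseteq\Supp G$ of dimension $k$.
\end{itemize}

\subsection{Asymptotic base loci and volumes}
Write $\mult_x$ for the Lelong number at $x$. Following \cite{Bou2}, set
\[
\Enn(\alpha)=\Big\{x\ \Big|\ \inf_{T\in\sK(\alpha)}\mult_xT>0\Big\},\qquad \EnK(\alpha)=\bigcap_{T\in\sK(\alpha)}\Sing T.
\]
These are empty exactly when $\alpha$ is nef, respectively K\"ahler. For an $\RR$-divisor on a projective manifold they equal $\mathbf B_-$ and $\mathbf B_+$ \cite{Tos1}. The set $\EnK(\alpha)$ has no isolated points, since an isolated pole can be removed by taking a local maximum with a smooth strictly plurisubharmonic function.

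For an irreducible $Z$ of dimension $d$, put
\[
\vol_{X|Z}(\xi)=\sup\big\{(\xi-N(T))^d\cdot Z'\ \big|\ T\in\sK(\xi),\ Z\not\subseteq\Sing T\big\},
\]
where $Z'$ is the strict transform and $\sup\varnothing=0$. This number is finite by \eqref{eq:mono}.

\begin{theorem}\label{thm:known}
The following hold on every compact K\"ahler $n$-fold $X$.
\begin{enumerate}
\item[(a)] \cite{Dem} Every K\"ahler current in $\xi$ is at least as singular as some member of $\sK(\xi)$.
\item[(b)] \cite[Theorem 3.17]{Bou2}, \cite[Section 2]{Tos1} If $\xi$ is big, some $T\in\sK(\xi)$ has $\Sing T=\EnK(\xi)$. For every model, $\EnK(\pi^*\xi)=\pi^{-1}\EnK(\xi)\cup\operatorname{Exc}(\pi)$.
\item[(c)] \cite{Bou1} The volume is continuous, invariant under passing to models, nondecreasing in pseudoeffective directions, and zero outside the big cone. On the big cone, $\vol(\xi)=\sup_{N\in\sN(\xi)}(\xi-N)^n$ and $\vol^{1/n}$ is concave.
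\item[(d)] \cite[Theorem C]{WN}, \cite[Theorem 1.1]{Vu} Let $\xi$ be big. If $G$ is a smooth prime divisor, then $\frac{d}{dt}\big|_{t=0}\vol(\xi+tG)=n\vol_{X|G}(\xi)$. For any $\RR$-divisor $G$ supported in $\EnK(\xi)$, this derivative is zero.
\item[(e)] \cite[Theorem 1.1]{Tos2} If $P,H$ are nef, then $\vol(P-H)\geq P^n-nP^{n-1}\cdot H$.
\end{enumerate}
\end{theorem}

We fix $T_0\in\sK(\alpha)$ with $\Sing T_0=\EnK(\alpha)$, and $\epsilon_0>0$ with $T_0\geq2\epsilon_0\omega$. Put $N_0=N(T_0)$. For $\epsilon\leq\epsilon_0$ the class $\alpha-\epsilon\omega$ is big and $N_0\in\sN(\alpha-\epsilon\omega)$.

\subsection{Newton--Okounkov bodies}
An ordinary flag centered at $x$ is a chain $X=Y_0\supset\dots\supset Y_n=\{x\}$ of irreducible analytic sets, smooth at $x$, with $Y_k$ of codimension $k$. Choose local coordinates with $Y_k=\{z_1=\dots=z_k=0\}$, and order $\NN^n$ lexicographically.

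An infinitesimal flag consists of the exceptional divisor $Y_1\cong\PP^{n-1}$ over $x$ and its linear subspaces $Y_{k+1}=\{z_1=\dots=z_k=0\}$, for some local coordinates at $x$. In this case we order $\NN^n$ first by $|a|=\sum a_i$ and then lexicographically.

In both cases let $\nu(f)$ be the smallest exponent occurring in $0\neq f\in\sO_{X,x}$. For ordinary flags this is the usual flag valuation. For infinitesimal flags the usual one is obtained from it by the unimodular map $a\mapsto(|a|,a_1,\dots,a_{n-1})$.

Put $\nu(\fa)=\min_{f\in\fa_x}\nu(f)$, and $\nu(T)=\lambda\nu(\fa)$ for $T$ of type $\fa^\lambda$. Note that
\begin{equation}\label{eq:mult}
\mult_xT\leq|\nu(T)|.
\end{equation}
The convex body $\Delta_{\ybul}(\alpha)$ is the closure of the set of vectors $\nu(T)$, for $T\in\alpha$ positive with analytic singularities. Convex combinations with $T_0$ show that $T\in\sK(\alpha)$ suffices. By \cite[Theorem 1.1]{DRWXZ}, the body of a big class $\xi$ with respect to a flag of submanifolds has volume $\vol(\xi)/n!$. We need this on all models at once. The lifting of flags used for this purpose also appears in \cite{DRWXZ}.

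\begin{proposition}\label{prop:models}
The valuation $\nu$ extends linearly to $\QQ$-divisors on models, with $\nu(\divi\fa)=\nu(\fa)$. If $\xi$ is a big class on a model, the closure $\Delta'(\xi)$ of $\nu(\sN(\xi))$ has volume $\vol(\xi)/n!$. Moreover $\Delta_{\ybul}(\alpha)\subseteq\Delta'(\alpha)$.
\end{proposition}

\begin{proof}
We first show that every model $Y$ is dominated by a model carrying a flag of submanifolds whose valuation is $g\circ\nu$, with $g\in\mathrm{GL}_n(\ZZ)$.

Work on the manifold carrying $\ybul$, in coordinates adapted to the flag at $Y_n$. After blowing up away from $Y_n$, all $Y_k$ are smooth. Blowing up $Y_k$, for $k\geq2$, produces a new flag: the strict transforms of $Y_1,\dots,Y_{k-1}$, followed by the copies of $Y_k,\dots,Y_n$ inside the last of these. The new coordinates are $z_i/z_k$ for $i<k$ and $z_i$ for $i\geq k$. On exponents, this replaces $a_k$ by $a_1+\dots+a_k$, a unimodular change that preserves the lexicographic order.

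The model $Y$ is the blow-up of an ideal $\fa$. Let $a$ be the smallest exponent occurring in $\fa$ at $Y_n$. By Dickson's lemma, all occurring exponents lie in finitely many sets $b+\NN^n$, with $b-a$ lexicographically nonnegative. Blow up $Y_2$ often enough, then $Y_3$, and so on. This makes all entries of every $b-a$ nonnegative, so $\fa$ becomes principal at the center of the flag. It remains to principalize $\fa$ and resolve the members of the flag away from that center.

Such flags define $\nu$ on all divisors. The result is independent of choices, because every $\QQ$-divisor on a model is a rational combination of divisors of ideals on $X$.

After applying $g^{-1}$, the bodies of $\xi$ on these models lie in $\Delta'(\xi)$ and increase with the model. They are convex and have the same positive volume, so they coincide. Each $N\in\sN(\xi)$ lives on one of these models, and therefore the common body is $\Delta'(\xi)$. The last assertion follows from $\nu(T)=\nu(N(T))$.
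\end{proof}

\section{Non-nef loci}

We begin with the criterion for membership in $\Enn(\alpha)$.

\begin{theorem}\label{thm:A}
For any flag $\ybul$ centered at $x$, one has $x\notin\Enn(\alpha)$ if and only if $\origin\in\Delta_{\ybul}(\alpha)$.
\end{theorem}

\begin{corollary}\label{cor:nef}
The class $\alpha$ is nef if and only if every point is the center of a flag $\ybul$ with $\origin\in\Delta_{\ybul}(\alpha)$.
\end{corollary}

The tool is the attenuation of singularities of Kiselman and Demailly \cite{Kis,Dem}. We prove the version we need, because Section 4 uses its last inequality. It is valid on curves too.

\begin{lemma}\label{lem:att}
There is a constant $C_0=C_0(X,\omega)$ with the following property. Let $Z\subsetneq X$ be a connected submanifold, $\xi$ a class on $X$, $N\in\sN(\xi)$, and $b>u:=\ord_ZN$. Then there is a $T\in\sK(\xi+C_0b\omega)$ with
\[
Z\not\subseteq\Sing T\quad\text{and}\quad N(T)\leq N-uE_Z.
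\]
In particular $N\geq uE_Z$.
\end{lemma}

\begin{proof}
Let $\theta\in\xi$ be a smooth form, and let $\varphi$ be a $\theta$-psh function on $X$ whose pullback has singularities $N$. Its Lelong numbers on $Z$ are at least $u$, with equality at a general point.

Fix finitely many charts $U_j$ and open sets $V_j'\Subset V_j\Subset U_j$, with the $V_j'$ covering $X$, and write $\theta=dd^ch_j$ on $U_j$. Let $M_j(y,r)$ be the supremum of $\varphi+h_j$ on the coordinate ball $B_j(y,r)$. For small $r_0>0$, put
\[
\varphi_j(y)=\inf_{0<r\leq r_0}\big(M_j(y,r)-b\log(r/r_0)\big)-h_j(y).
\]
Kiselman's minimum principle \cite{Kis} shows that $\varphi_j$ is $\theta$-psh near $\overline{V_j}$. It satisfies $\varphi_j\geq\varphi$, and it is finite wherever the Lelong number of $\varphi$ is less than $b$.

There is an $L\geq1$, depending only on the charts, such that $B_j(y,r/L)\subseteq B_k(y,r)$ on overlaps. Take $r_0$ so small that each $h_j$ oscillates by at most $b/2$ on these balls. Then $|\varphi_j-\varphi_k|\leq b(1+\log L)$. Choose smooth functions $\chi_j\leq0$, equal to $0$ on $V_j'$ and to $-1$ near $\partial V_j$, and set
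\[
\psi(y)=\max_{j:\,y\in V_j}\big(\varphi_j(y)+b(2+\log L)\chi_j(y)\big).
\]
Near $\partial V_j$ the $j$th term is dominated by another one. Hence $\psi$ is $(\theta+Cb\omega)$-psh, with $C$ depending only on $\omega$, the charts and the $\chi_j$.

Suppose $y\in V_j$ has coordinate distance $0<\rho<r_0/2$ from $Z$, attained at $z$. We claim that for all $r\leq r_0$,
\[
M_j(y,r)-u\log(r/r_0)\geq(\varphi+h_j)(y)-u\log(2\rho/r_0).
\]
This is clear for $r\leq2\rho$. For $r\geq2\rho$, the bound on the Lelong number at $z$ gives
\[
M_j(y,r)\geq M_j(z,r/2)\geq M_j(z,\rho)+u\log\frac r{2\rho}\geq(\varphi+h_j)(y)+u\log\frac r{2\rho}.
\]
Since $b>u$, the claim yields $\psi\geq\varphi-u\log\operatorname{dist}(\cdot,Z)-O(1)$ on $X\setminus Z$. Now apply Theorem~\ref{thm:known}(a) to the K\"ahler current $\theta+(C+1)b\omega+dd^c\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $\origin\in\Delta_{\ybul}(\alpha)$, then $x\notin\Enn(\alpha)$ by \eqref{eq:mult}.

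Conversely, let $x\notin\Enn(\alpha)$ and let $\lambda\in(0,1)$ be rational. Lemma~\ref{lem:att} with $Z=\{x\}$ gives $T\in\sK(\alpha+\frac{\lambda\epsilon_0}{1-\lambda}\omega)$ with $x\notin\Sing T$. The current $(1-\lambda)T+\lambda(T_0-\epsilon_0\omega)\in\sK(\alpha)$ has valuation $\lambda\nu(T_0)$. Let $\lambda\to0$.
\end{proof}

\section{Non-K\"ahler loci}

We turn to Theorem B. It is contained in the following statement about one flag at a time.

\begin{theorem}\label{thm:B}
Let $\ybul$ be a flag centered at $x$. The following are equivalent.
\begin{enumerate}
\item $x\notin\EnK(\alpha)$.
\item $\Delta_t\subseteq\Delta_{\ybul}(\alpha)$ for some $t>0$.
\item $\liminf_{t\to0}\delta_{\ybul}(\alpha;t)/t^{n-1}=0$.
\end{enumerate}
If $\alpha$ is nef and $\ybul$ is ordinary, they are equivalent to
\begin{enumerate}
\item[(4)] The closed cone spanned by $\Delta_{\ybul}(\alpha)$ is $\RR^n_+$.
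\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:kahler}
A big class is K\"ahler if and only if every point is the center of a flag satisfying (3). A big $\RR$-divisor $D$ on a projective manifold is ample if and only if every point is the center of an ordinary flag for which $\Delta_{\ybul}(D)$ contains the origin and satisfies (4).
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:B} with Corollary~\ref{cor:nef}.
\end{proof}

The link with Theorem C is that vanishing along a subvariety keeps valuation vectors away from a coordinate subspace of the same dimension.

\begin{lemma}\label{lem:slab}
Let $Z\ni x$ be an irreducible analytic set of dimension $0<d<n$. There is a set $J\subseteq\{1,\dots,n\}$ of $n-d$ indices such that $\ell(a)=\sum_{j\in J}a_j$ satisfies, for all $u>0$,
\[
n!\,\vol_{\RR^n}\big(\Delta_{\ybul}(\alpha)\cap\{\ell<u\}\big)\leq\vol(\alpha)-\vol(\alpha-uE_Z).
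\]
\end{lemma}

\begin{proof}
Let $\mathfrak i\subseteq\sO_{X,x}$ be the ideal of $Z$, and let $\Gamma=\nu(\mathfrak i\setminus0)$. We claim that there is a set $I$ of $d$ indices such that no element of $\Gamma$ is supported in $I$.

Otherwise, since $\Gamma+\NN^n=\Gamma$, there is a $b$ such that every $a\in\NN^n\setminus\Gamma$ has at most $d-1$ entries exceeding $b$. Then only $O(m^{d-1})$ such $a$ have $|a|\leq m$. The corresponding monomials span $\sO_{X,x}/(\mathfrak i+\fm_x^{m+1})$, because a monomial with exponent in $\Gamma$ is congruent to a combination of larger ones. This contradicts $\dim_xZ=d$.

Let $J$ be the complement of $I$. Suppose that $f$ vanishes to order at least $k$ along $Z$, and let $a=\nu(f)$. If $\ell(a)<k$, then $\big(\prod_{j\in J}\partial_j^{a_j}\big)f$ lies in $\mathfrak i$ and its valuation is supported in $I$, which is impossible. Hence $\ell(\nu(\fa))\geq\ord_Z\fa$ for every coherent ideal $\fa\neq0$.

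Now let $N\in\sN(\alpha)$ live on $\pi\colon Y\to X$, and choose an effective divisor $G$ with $-G$ relatively ample. As $-N$ is nef on the fibers of $\pi$, the divisor $-(N+\gamma G)$ is relatively ample for rational $\gamma>0$. So a multiple of $N+\gamma G$ is the divisor of an ideal on $X$. Letting $\gamma\to0$ gives $\ell(\nu(N))\geq\ord_ZN$.

By continuity we may assume that $u$ is rational. If $\alpha-uE_Z$ is not big, the assertion follows at once from Proposition~\ref{prop:models}. If it is big, we have just shown that
\[
\Delta'(\alpha-uE_Z)+u\,\nu(E_Z)\subseteq\Delta'(\alpha)\cap\{\ell\geq u\},
\]
and we conclude by taking volumes.
\end{proof}

\begin{proposition}\label{prop:defect}
Suppose that $x$ lies on a $d$-dimensional component $Z$ of $\EnK(\alpha)$, and let $\ybul$ be centered at $x$. For every $0<\eta<1$ there is a $C>0$ such that
\[
\delta_{\ybul}(\alpha;t)\geq C^{-1}t^{d/(1-\eta)}\qquad(0<t\leq1).
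\]
If $d=n-1$, one can take $\eta=0$.
\end{proposition}

\begin{proof}
We may assume that $\delta_{\ybul}(\alpha;t)<t/4n$. Let $\delta$ lie strictly between these two numbers. If the ball of radius $\delta$ about $a$ is contained in $\Delta_t$, then $a\in\Delta_{\ybul}(\alpha)$. Indeed, a separating hyperplane would otherwise give a point of $\Delta_t$ at distance greater than $\delta$ from the body.

With $J$ as in Lemma~\ref{lem:slab}, the body therefore contains the box
\[
\delta\leq a_j\leq2\delta\quad(j\in J),\qquad t/4n\leq a_i\leq t/2n\quad(i\notin J).
\]
On this box $\ell<3n\delta$. Lemma~\ref{lem:slab} and Theorem~\ref{thm:C} below give
\[
\delta^{n-d}(t/4n)^d\leq\vol(\alpha)-\vol(\alpha-3n\delta E_Z)\leq C'\delta^{n-d+1-\eta}.
\]
Divide by $\delta^{n-d}$ and let $\delta$ decrease to $\delta_{\ybul}(\alpha;t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
$(1)\Rightarrow(2)$. Let $\fa_i$ be the ideal of $Y_i$ if the flag is ordinary, and the $\fm_x$-primary ideal $(z_1,\dots,z_i)+\fm_x^2$ if it is infinitesimal. In both cases $\nu(\fa_i)$ is the basis vector $\be_i$. There is a quasi-psh function $\psi_i$ on $X$ with singularities of type $\fa_i$ \cite[Section 2]{Bou1}. For small rational $t$, the current $T_0+t\,dd^c\psi_i$ is positive. Since $\nu(T_0)=\origin$, it has valuation $t\be_i$, and (2) follows by convexity.

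The implications $(2)\Rightarrow(3)$ and $(2)\Rightarrow(4)$ are clear.

$(3)\Rightarrow(1)$. A component of $\EnK(\alpha)$ through $x$ would have dimension $1\leq d\leq n-1$. Proposition~\ref{prop:defect} with $d/(1-\eta)=n-1$ would then contradict (3).

$(4)\Rightarrow(1)$. Assume that $\alpha$ is nef, $\ybul$ is ordinary, and $x\in\EnK(\alpha)$. After blowing up away from $x$, all $Y_i$ are smooth. By \cite[Theorem 1.1]{CT1}, the non-K\"ahler locus of a nef and big class is the union of the positive-dimensional irreducible $Z$ with $\alpha^{\dim Z}\cdot Z=0$. Choose such a $Z\ni x$ of minimal dimension $d$, and let $k$ satisfy $Z\subseteq Y_{k-1}$ and $Z\not\subseteq Y_k$. The divisor $Y_k\subset Y_{k-1}$ cuts out an effective cycle on $Z$ with a component through $x$. By minimality, $\alpha^{d-1}\cdot Y_k\cdot Z>0$.

Let $\gamma>0$. By (4), there are $t>0$ and a positive current $T\in\alpha$ with analytic singularities such that $a=\nu(T)$ has $\ell^1$-distance at most $\gamma t$ from $t\be_k$. For $i=1,\dots,k-1$ in turn, subtract $a_i[Y_i]$ and restrict to $Y_i$. Finally subtract $a_k[Y_k]$. The result is a positive current on $Y_{k-1}$ with analytic singularities, in the class $\alpha-\sum_{i\leq k}a_iY_i$, where $Y_i$ stands for the restriction of its class in $Y_{i-1}$. By \eqref{eq:mult}, its Lelong number at $x$ is at most $a_{k+1}+\dots+a_n\leq\gamma t$.

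Apply Lemma~\ref{lem:att} on $Y_{k-1}$, at the point $x$ and with $b=2\gamma t$. The resulting current is not singular at $x$, so it can be restricted to $Z$. Hence
\[
0\leq\alpha^{d-1}\cdot\Big(\alpha-\sum_{i\leq k}a_iY_i+2C_0\gamma t\,\omega\Big)\cdot Z\leq-t\,\alpha^{d-1}\cdot Y_k\cdot Z+C\gamma t,
\]
with $C$ independent of $\gamma$ and $t$. This is impossible for small $\gamma$.
\end{proof}

We close with two examples. They use projective bundles over abelian varieties, a device going back to Cutkosky \cite{Cut}.

\begin{example}\label{ex:inf}
For $1\leq d\leq n-1$ we construct a nef and big $\RR$-divisor class $\alpha$, with $\EnK(\alpha)$ irreducible of dimension $d$, and an infinitesimal flag at a point of $\EnK(\alpha)$ with $\delta_{\ybul}(\alpha;t)=O(t^d)$.

Let $R\subset\RR^d$ be the ring of integers of a totally real number field of degree $d$, and let $A=\CC^d/(R+iR)$. As $A\cong(\CC/\ZZ[i])^d$, every real $(1,1)$-class on $A$ is an $\RR$-divisor class. Put $\beta_j=i\,dz_j\wedge d\bar z_j$.

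There is a $\kappa>0$ with the following property. Whenever $b_1,\dots,b_d>0$ and $0<\lambda\leq\kappa(b_1\cdots b_d)^{1/d}$, some $(\sum b_j\beta_j)$-psh function equals $\lambda\log|z|+O(1)$ near $0$ and is locally bounded elsewhere. For $(b_j)$ in a compact set, one simply cuts off $\log|z|$. The general case follows by scaling and by Dirichlet's unit theorem, since the units of $R$ act on $A$ by automorphisms and act cocompactly on $\{b_1\cdots b_d=1\}$.

Let $\beta=\beta_1+\dots+\beta_{d-1}$, and let $L$ be a very ample hermitian line bundle with curvature $\beta_L\geq\beta_d$. For small rational $t$ we obtain a rational $s=O(t^d)$ and a $(\beta+s\beta_L)$-psh function $\psi$ with an isolated pole $2t\log|z|$. Near $0$, take its maximum with $t\log\max_{j\leq i}|z_j|-C$ for large $C$. This gives $(\beta+s\beta_L)$-psh functions $\psi_i$ of type $((z_1,\dots,z_i)+(z)^2)^t$.

Let $X$ be the projective completion of the total space of $(L^{-1})^{\oplus(n-d)}$, with fiber coordinates $y_j$, zero section $Z$, and divisor at infinity $D_\infty$. Put $\alpha=\beta+D_\infty$. The system $|D_\infty|$ is free, contracts $Z$, and embeds its complement. Thus $\alpha$ is nef and big, and $\EnK(\alpha)\subseteq Z$. Equality holds because $\alpha|_Z=\beta$ is not big.

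The functions $g_j=\log\max_{k\leq j}\|y_k\|$ satisfy $dd^cg_j+[D_\infty]\geq\beta_L$. Hence $\beta+[D_\infty]+dd^c\varphi$ is positive for
\[
\varphi=0,\qquad\varphi=\psi_i+sg_{n-d},\qquad\varphi=tg_j.
\]
Take the infinitesimal flag given by the coordinates $(z,y)$ at $x=(0,0)$. The valuations of these currents are $\origin$, $t\be_i+s\be_n$ and $t\be_{d+j}$. Therefore $\delta_{\ybul}(\alpha;t)\leq s=O(t^d)$.
\end{example}

\begin{example}\label{ex:ord}
For $n\geq3$ there is an ordinary flag, centered at a point of the non-K\"ahler locus of a big class, with $\delta_{\ybul}=O(t^{n-2})$.

Take $(X,\alpha,x)$ from Example~\ref{ex:inf} with $d=n-2$ and one fiber coordinate $y$. Let $\zeta$ be an affine coordinate on $\PP^1$, and $h$ the Fubini--Study form. Blow up $(x,0)\in X\times\PP^1$, with exceptional divisor $G$, and put $\hat\alpha=\alpha+h-G$. This class is big, since $\alpha+h$ is big and $\alpha+h-2G$ is pseudoeffective.

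Let $(l_1,\dots,l_d)=(z_1,\dots,z_{d-1},z_d-\zeta)$. The coordinates $\zeta,y/\zeta,l_1/\zeta,\dots,l_d/\zeta$ define a point $\hat x\in G$ and an ordinary flag, consisting of $G$ and linear subspaces of $G$. The point $\hat x$ lies on the strict transform of $Z\times\PP^1$, where $\hat\alpha$ is not big. So $\hat x\in\EnK(\hat\alpha)$.

Repeat the gluing above, now with $t\log\big(\max_{j\leq i}|l_j|/\sqrt{1+|\zeta|^2}\big)-C$, which is $th$-psh over a neighborhood of $0\in A$. Adding multiples of $[\zeta=0]$, we find positive currents in $\alpha+h$ whose singularities at $(x,0)$ have types
\[
\zeta,\qquad\zeta\,y^s(z)^t,\qquad\zeta^{1-t}y^t,\qquad\zeta^{1-t}y^s\big((l_1,\dots,l_i)+(z)^2\big)^t.
\]
After pulling back and subtracting $[G]$, their valuations are
\[
\origin,\qquad t\be_1+s(\be_1+\be_2),\qquad t\be_2,\qquad t\be_{i+2}+s(\be_1+\be_2).
\]
Thus $\delta_{\ybul}(\hat\alpha;t)=O(t^{n-2})$. For $n\geq4$, the body contains the origin and satisfies (4).
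\end{example}

\section{Restricted volumes along the non-K\"ahler locus}

It remains to prove Theorem C. Fix an irreducible component $Z$ of $\EnK(\alpha)$, of dimension $d$ and codimension $c$. Write $E=E_Z$ and
\[
K(s)=\vol_{X|Z}(\alpha+s\omega).
\]
The function $K$ is finite and nondecreasing.

\begin{theorem}\label{thm:C}
For every $0<\eta<1$ there is a $C$ such that, for $0<s\leq1$,
\[
K(s)\leq Cs^{1-\eta},\qquad\vol(\alpha)-\vol(\alpha-sE)\leq Cs^{c+1-\eta}.
\]
If $c=1$, one can take $\eta=0$.
\end{theorem}

\begin{remark}
The conjecture of \cite{CT2} is the assertion that $K(s)\to0$. The exponents $1$ and $c+1$ cannot be increased. Indeed, in Example~\ref{ex:inf} the function $K(s)=(\beta+s\omega)^d\cdot Z$ is comparable to $s$, and a larger second exponent would contradict that example through the proof of Proposition~\ref{prop:defect}.
\end{remark}

By Theorem~\ref{thm:known}(b), the strict transform of $Z$ under an embedded resolution is again a component of the non-K\"ahler locus. Passing to this resolution and to a larger K\"ahler form can only increase $K$. We therefore assume that $Z$ is smooth and that $H=\omega-E$ is a K\"ahler class on its blow-up. We choose $T_0$, $N_0$, $\epsilon_0$ and $C_0$ after this reduction. By Lemma~\ref{lem:att}, $N_0\geq u_0E$ with $u_0=\ord_ZN_0>0$.

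The first lemma estimates a loss of volume from both sides. The upper bound is quadratic in $\tau$, and the lower bound will turn out to be linear.

\begin{lemma}\label{lem:two}
Let $\xi=\alpha-\epsilon\omega$ with $0\leq\epsilon\leq\epsilon_0$. Let $A,B,D\in\sN(\xi)$ with $A\leq B\leq N_0$, and put $A_\tau=(1-\tau)A+\tau B$ for a rational $\tau\in[0,1]$. Then
\begin{align*}
\sum_F\big(v_F(A_\tau)-v_F(D)\big)_+\,(\xi-D)^{n-1}\cdot F&\leq\vol(\xi)-(\xi-A_\tau)^n\\
&\leq C_n\tau^2\big(\vol(\xi)-(\xi-B)^n\big)+r(A).
\end{align*}
Here $F$ runs over the prime divisors of any sufficiently high model, $C_n$ depends only on $n$, and, for fixed $\epsilon$, one has $r(A)\to0$ as $(\xi-A)^n\to\vol(\xi)$.
\end{lemma}

\begin{proof}
Put $D'=\min(D,A_\tau)$. By \eqref{eq:mono},
\[
\vol(\xi)-(\xi-A_\tau)^n\geq(\xi-D')^n-(\xi-A_\tau)^n\geq(\xi-D')^{n-1}\cdot(A_\tau-D').
\]
A component $F$ of $A_\tau-D'$ does not occur in the effective divisor $D-D'$. Hence $(\xi-D')^{n-1}\cdot F\geq(\xi-D)^{n-1}\cdot F$, and the first inequality follows.

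For the second, let $P=\xi-A$ and $p(\tau)=P^n-(\xi-A_\tau)^n$. This polynomial has degree at most $n$, vanishes at $0$, and satisfies $0\leq p\leq p(1)$ on $[0,1]$. All norms on polynomials of degree at most $n$ are equivalent, so $|p''|\leq C_np(1)$ on $[0,1]$. Moreover $p'(0)=nP^{n-1}\cdot(B-A)\leq nP^{n-1}\cdot N_0$. Taylor's formula gives the second inequality with
\[
r(A)=\vol(\xi)-P^n+nP^{n-1}\cdot N_0.
\]

Finally, on a model carrying $N_0$, fix a K\"ahler class $H'$ such that $H'+N_0$ and $H'-\xi$ are K\"ahler. Apply Theorem~\ref{thm:known}(e) to $P+t(H'+N_0)$ and $tH'$. For $0<t\leq1$ we get
\[
\vol(\xi+tN_0)\geq\vol(P+tN_0)\geq P^n+ntP^{n-1}\cdot N_0-Ct^2.
\]
The constant $C$ is independent of $A$, because $H'-P$ is pseudoeffective, so that products of $P$ with nef classes are bounded by those of $H'$. The divisor $N_0$ lies over $\EnK(\alpha)\subseteq\EnK(\xi)$. Theorem~\ref{thm:known}(b),(d) therefore gives $\vol(\xi+tN_0)=\vol(\xi)+o(t)$. Letting $P^n\to\vol(\xi)$ and then $t\to0$, we obtain $P^{n-1}\cdot N_0\to0$.
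\end{proof}

\begin{lemma}\label{lem:loss}
There is a $C_1\geq1$ such that, for $\xi=\alpha-\epsilon\omega$ with $0\leq\epsilon\leq\epsilon_0$ and for all $w>0$,
\[
\vol(\xi)-\vol(\xi-wE)\leq C_1w^cK(C_1w).
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:known}(c),(d), the function $u\mapsto\vol(\xi-uE)$ is continuous, and it is continuously differentiable where it is positive. We bound its derivative at rational $u\in(0,w)$. By (d), it suffices to show that
\[
P^{n-1}\cdot E'\leq Cw^{c-1}K(Cw),\qquad P=\xi-uE-N(S),
\]
for every $S\in\sK(\xi-uE)$ on the blow-up of $Z$ with $E\not\subseteq\Sing S$. Here $E'$ is the strict transform of $E$.

The divisor $N(S)+uE$ lies in $\sN(\alpha)$ and has order $u$ along $Z$. Lemma~\ref{lem:att} with $b=w$ gives $T\in\sK(\alpha+C_0w\omega)$ with $Z\not\subseteq\Sing T$ and $N(T)\leq N(S)$. Let $M=\alpha+C_0w\omega-N(T)$. Then
\[
M+uH-P=(\epsilon+C_0w+u)\omega+N(S)-N(T),
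\]
and \eqref{eq:mono} yields $P^{n-1}\cdot E'\leq(M+wH)^{n-1}\cdot E'$.

Let $Z'$ be the strict transform of $Z$ on the model of $N(T)$; we may assume it smooth. The divisor $E'$ is bimeromorphic to $E\times_ZZ'$, and $M|_{E'}$ is pulled back from $Z'$. Thus $M^j\cdot H^{n-1-j}\cdot E'=0$ for $j>d$. For $j\leq d$, integrating the $(n-1-j)$th power of a K\"ahler form in $H$ over the fibers of $E\to Z$ gives a fixed smooth form on $Z$. It is bounded by $C\omega^{d-j}$, so
\[
M^j\cdot H^{n-1-j}\cdot E'\leq C\,M^j\cdot\omega^{d-j}\cdot Z'.
\]
Summing over $j$, we find
\[
(M+wH)^{n-1}\cdot E'\leq C'w^{c-1}(M+w\omega)^d\cdot Z'\leq C'w^{c-1}K((C_0+1)w).\qedhere
\]
\end{proof}

Next we introduce multiplicities along $Z$. For a class $\xi$ on $X$, let $\sN_Z(\xi)$ consist of those $N\in\sN(\xi)$ for which the image of $\Supp N$ is contained in $Z$ near a general point of $Z$. Since $Z$ is a component of $\EnK(\alpha)$, the divisor $N_0$ has this property. We write $N\leq_ZN'$ if $v_F(N)\leq v_F(N')$ for all prime divisors $F$ over $X$ with image $Z$.

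For divisors $N_1,\dots,N_c$ of this kind on a model $\pi\colon Y\to X$, define
\[
\mu(N_1,\dots,N_c)=\sum_{\pi(F)=Z}v_F(N_c)\;(-N_1)\cdots(-N_{c-1})\cdot F_z,
\]
where $F_z$ is the fiber of $F$ over a general $z\in Z$. This is the mixed multiplicity on a transversal slice. More precisely, it is $(-1)^{c-1}$ times the intersection number of the compact divisors cut out by the $N_i$ on the preimage of a small general $c$-dimensional polydisc transversal to $Z$. Hence $\mu$ is symmetric, multilinear and independent of the model.

Each $-N_i$ is nef on $F_z$, so $\mu$ is monotone for $\leq_Z$ in every variable. We abbreviate $\mu(N)=\mu(N,\dots,N)$, so that $\mu(E)=1$, and set
\[
m(\epsilon)=\inf\{\mu(N)\mid N\in\sN_Z(\alpha-\epsilon\omega)\}\qquad(0<\epsilon\leq\epsilon_0).
\]

\begin{lemma}\label{lem:mult}
Assume that $K(s)>0$ for all $s>0$.
\begin{enumerate}
\item The function $m(\epsilon)/\epsilon^c$ is nondecreasing, and its limit $m_0$ at $0$ is positive.
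\item There is a $q>0$ such that, for every $\epsilon\leq\epsilon_0/2$, some $N\in\sN_Z(\alpha-\epsilon\omega)$ satisfies $N\leq_Zq\epsilon E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $s>0$ choose $T_s\in\sK(\alpha+s\omega)$ with $Z\not\subseteq\Sing T_s$. Let $N\in\sN_Z(\alpha-\epsilon'\omega)$, and let $\lambda$ be rational with $\epsilon/\epsilon'<\lambda<1$. For small $s$,
\[
\lambda N+(1-\lambda)N(T_s)\in\sN_Z(\alpha-\epsilon\omega),
\]
and this divisor agrees with $\lambda N$ over a general point of $Z$. This proves the monotonicity in (1). It also proves (2), on taking $N=N_0$ and $\epsilon'=\epsilon_0$, because $N_0\leq_Zq_0E$ for some $q_0$.

Every $N\in\sN(\alpha-\epsilon\omega)$ has $\ord_ZN\geq\epsilon/C_0$. Otherwise Lemma~\ref{lem:att} would give $T\in\sK(\alpha)$ with $Z\not\subseteq\Sing T$. Hence $N\geq(\epsilon/C_0)E$, and $m_0\geq C_0^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
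By Lemma~\ref{lem:loss} with $\epsilon=0$, it is enough to bound $K(s)$ for small $s$. We may assume that $K(s)>0$ for all $s>0$.

\emph{The case $c=1$.} Let $T\in\sK(\alpha+s\omega)$ with $Z\not\subseteq\Sing T$, and put $M=\alpha+s\omega-N(T)$. Choose a rational $\lambda\in[s/\epsilon_0,2s/\epsilon_0]$. Then $D=(1-\lambda)N(T)+\lambda N_0$ lies in $\sN(\alpha)$, and $\alpha-D-(1-\lambda)M$ is nef.

Apply Lemma~\ref{lem:two} with $\xi=\alpha$, $B=N_0$ and $\tau=2\lambda$. Keep only the term of the strict transform $Z'$, and let $(\alpha-A)^n\to\vol(\alpha)$ with $A\leq N_0$. This gives
\[
\lambda u_0(1-\lambda)^{n-1}M^{n-1}\cdot Z'\leq4C_n\lambda^2\vol(\alpha).
\]
Hence $K(s)=O(s)$.

\emph{The general case.} We show that there is a constant $C_2\geq1$ with the following property: for every rational $0<\kappa<1/2n$,
\begin{equation}\label{eq:rec}
K(\kappa\epsilon)\leq C_2\,\kappa\,K(C_2\epsilon)\qquad\text{for all sufficiently small }\epsilon>0.
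\end{equation}
The admissible range of $\epsilon$ may depend on $\kappa$. Put $\xi=\alpha-\epsilon\omega$ and $\tau=2n\kappa$.

\emph{Choice of $D$.} For small $\epsilon$, Lemma~\ref{lem:mult} provides $N\in\sN_Z(\alpha-(2+\kappa)\epsilon\omega)$ with
\[
\mu(N)\leq(1+\kappa)\,m_0\,(2+\kappa)^c\epsilon^c,\qquad N\leq_Z3q\epsilon E.
\]
To get both properties at once, take the minimum of two divisors having one each. Choose also $T\in\sK(\alpha+\kappa\epsilon\omega)$ with $Z\not\subseteq\Sing T$, such that $M=\alpha+\kappa\epsilon\omega-N(T)$ satisfies $M^d\cdot Z'\geq K(\kappa\epsilon)/2$. Set
\[
D=\tfrac12\big(N+N(T)\big)\in\sN_Z(\xi).
\]
Then $\mu(D)=2^{-c}\mu(N)\leq(1+\kappa)^{c+1}m_0\epsilon^c$. Since $c+1\leq n$, we obtain
\begin{equation}\label{eq:almost}
(1-n\kappa)\mu(D)\leq m_0\epsilon^c\leq m(\epsilon)\leq\mu(D).
\end{equation}

The class $\xi-D$ is the average of the nef classes $M$ and $M'=\alpha-(2+\kappa)\epsilon\omega-N$. A prime divisor $F$ with image $Z$ maps onto $Z'$, and $M'|_{F_z}=-2D|_{F_z}$. The projection formula therefore gives
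\begin{equation}\label{eq:mass}
(\xi-D)^{n-1}\cdot F\geq2^{1-n}M^d\cdot M'^{\,c-1}\cdot F\geq2^{-d-1}K(\kappa\epsilon)\,(-D)^{c-1}\cdot F_z.
\end{equation}

\emph{Choice of $A$ and $B$.} Take a rational $w\in[3q\epsilon,4q\epsilon]$, so that $2D\leq_ZwE$. For small $\epsilon$, the class $\xi-wE$ is big and $wE\leq N_0$. Let $\gamma>0$. Choose $B\in\sN(\xi-wE)+wE$ and $A\in\sN(\xi)$ with
\[
(\xi-B)^n\geq\vol(\xi-wE)-\gamma,\qquad(\xi-A)^n\geq\vol(\xi)-\gamma.
\]
Replace $B$ by $\min(B,N_0)$, and then $A$ by $\min(A,B,D)$. Both inequalities persist, $A$ and $B$ now lie in $\sN_Z(\xi)$, and still $B\geq wE$.

From $A\leq D$ we get $\mu(D,\dots,D,A)\geq\mu(A)\geq m(\epsilon)$. From $2D\leq_ZB$ we get $\mu(D,\dots,D,B)\geq2\mu(D)$. Together with \eqref{eq:almost}, these give
\begin{equation}\label{eq:gain}
\mu(D,\dots,D,A_\tau)-\mu(D)\geq\big((1-\tau)(1-n\kappa)+2\tau-1\big)\mu(D)\geq n\kappa\,m_0\epsilon^c.
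\end{equation}

\emph{Comparison.} In the sum of Lemma~\ref{lem:two}, keep only the divisors with image $Z$, apply \eqref{eq:mass}, and use $y_+\geq y$. By \eqref{eq:gain}, the sum is at least $2^{-d-1}K(\kappa\epsilon)\,n\kappa\,m_0\epsilon^c$. Bound the other end of Lemma~\ref{lem:two} by Lemma~\ref{lem:loss}, and let $\gamma\to0$. The result is
\[
2^{-d-1}n\,m_0\,\kappa\,\epsilon^cK(\kappa\epsilon)\leq C_n(2n\kappa)^2\,C_1(4q\epsilon)^cK(4C_1q\epsilon).
\]
None of $m_0$, $q$, $C_1$, $C_n$ depends on $\kappa$ or $\epsilon$, so \eqref{eq:rec} follows.

\emph{Iteration.} Given $\eta$, choose $\kappa$ so small that $\rho=\kappa/C_2$ satisfies $C_2^2\leq\rho^{-\eta}$. Then \eqref{eq:rec} says that $K(\rho s)\leq\rho^{1-\eta}K(s)$ for all $s\leq s_0$, with some $s_0>0$. Hence $K(\rho^js_0)\leq\rho^{j(1-\eta)}K(s_0)$ for all $j\geq0$. As $K$ is nondecreasing, $K(s)=O(s^{1-\eta})$.
\end{proof}

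\end{document}
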